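\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Move}{\textsc{Move}}
\newcommand{\Expand}{\textsc{Expand}}
\newcommand{\Grow}{\textsc{Grow}}
\renewcommand{\epsilon}{\varepsilon}

\title{An Almost Constant Approximation for the\\ Submodular Santa Claus Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In the Santa Claus problem, indivisible resources are divided among players, and
the smallest value obtained by a player should be as large as possible.

For general additive valuations, the best approximation ratio in quasi-polynomial
time has been polylogarithmic since the work of Chakrabarty, Chuzhoy, and Khanna
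[FOCS'09]. Bamas, Morell, and Rohwedder [2024] extended this guarantee to monotone
submodular valuations. We give a deterministic $2^{O(\log^* n)}$-approximation
algorithm with running time $n^{O(\log n)}$ for monotone submodular valuations.
To our knowledge, no sublogarithmic ratio was known in quasi-polynomial time, even
for additive valuations.

The algorithm replaces the rounding of a lifted linear program by a recursive
greedy procedure. A chain of $O(\log^* n)$ data structures, each losing a constant
factor, lets an ascending auction consume the greedy solutions one level at a time.
\end{abstract}

\section{Introduction}
Max-min fairness judges an allocation by the player who is worst off. With
indivisible resources, optimizing this criterion is known as the Santa Claus
problem. The distance between its known upper and lower bounds is among the largest
for a basic allocation problem.

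\paragraph{Problem setting.}
There is a set $P$ of players and a set $R$ of resources, and $n=|P|+|R|$. Every
player $p$ has a valuation $f_p:2^R\to\R_{\ge0}$ with $f_p(\emptyset)=0$ that is
monotone and submodular. The latter means
\[
 f_p(X\cup Y)+f_p(X\cap Y)\le f_p(X)+f_p(Y)\qquad\text{for all }X,Y\subseteq R .
\]
We look for disjoint bundles $(R_p)_{p\in P}$ that maximize $\min_p f_p(R_p)$.
Valuations are accessed by value queries, and running times omit a factor
polynomial in the encoding length of the answers.

Already for additive valuations, a ratio below $2$ is NP-hard~\cite{BD05}. On the
positive side, Chakrabarty, Chuzhoy, and Khanna~\cite{CCK09} obtained for this case
an $n^\epsilon$-approximation in time $n^{O(1/\epsilon)}$ and a polylogarithmic
approximation in time $n^{O(\log n/\log\log n)}$. Bamas, Morell, and
Rohwedder~\cite{BMR24} proved the same two bounds for submodular valuations. As
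functions of $n$, these have remained the best guarantees; see~\cite{CFHLZ26} for a
recent account.

The closest result below the logarithmic barrier is due to Bamas and
Rohwedder~\cite{BR23}. They gave a $\mathrm{poly}(\log\log n)$-approximation in
quasi-polynomial time for max-min degree arborescence, a special case of the
additive problem introduced by Bateni, Charikar, and Guruswami~\cite{BCG09}. In the
general problem, the edges of the arborescence become paths in a shared flow
network. They name the dependencies created by these paths as an obstacle to
extending their use of the Lov\'asz Local Lemma.

\paragraph{Contribution and outline.}
We improve the ratio for the general problem from polylogarithmic to almost
constant.

\begin{theorem}\label{thm:main}
For every integer $1\le h\le\lceil\log_2 n\rceil$, the Submodular Santa Claus
problem has a deterministic algorithm with running time $n^{O(h)}$ and
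approximation ratio $O(n^{1/h})+2^{O(\log^* h)}$. In particular, it has
\begin{itemize}
 \item a $2^{O(\log^* n)}$-approximation in time $n^{O(\log n)}$, and
 \item an $O(\log^\epsilon n)$-approximation in time $n^{O(\log n/\log\log n)}$,
 for every constant $\epsilon>0$.
\end{itemize}
\end{theorem}

Here $\log^*$ is the iterated logarithm, so the first ratio grows more slowly than
$\log\log\cdots\log n$ with any fixed number of logarithms. It improves
on~\cite{BMR24}, on~\cite{CCK09} for additive valuations, and on~\cite{BR23} for
arborescences. The second bound has the running time of~\cite{BMR24}. For constant
$h$ we recover the known $O(n^\epsilon)$ ratio, now without randomization. We obtain
neither a constant ratio nor a polylogarithmic ratio in polynomial time.

As in earlier work, solutions are described by trees. A player collects many small
resources, each of which may force another player to give up a big resource, and
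that player collects small resources in turn. The proof has three steps.
\begin{enumerate}
 \item An ascending auction reduces the problem to an online \emph{supply problem},
 in which trees must be delivered one level at a time while the network changes.
 \item A recursive greedy algorithm solves the version of the supply problem in
 which all $h$ levels are delivered at once.
 \item A solution that delivers $m$ levels at a time is turned into one that
 delivers $O(\log m)$ levels at a time, at the loss of a constant factor.
\end{enumerate}

A special case shows the idea of the second step. Suppose a layered graph contains a
complete $k$-ary tree, and we build a $k/4$-ary tree by trying all children
recursively, never reusing a vertex. Charge $(2/k)^d$ for each unavailable vertex at
depth $d$ of the hidden tree, and suppose that the initial charge is below $1$. Our
own tree adds at most $\sum_{d\ge1}(k/4)^d(2/k)^d=1$. Seen from a child of the root,
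charges are multiplied by $k/2$, so one of the $k$ hidden children again has charge
below $1$. By induction, the search never gets stuck. This argument only counts, and
so it extends to flow networks: inserting one path into a flow destroys at most one
path of another flow, provided that we may pair up the endpoints anew.

The greedy algorithm needs a separate copy of the network for each depth and each
order of magnitude of value. The third step removes the copies for depths, and the
auction removes those for values.

Several tools are borrowed. Recursive greedy algorithms are known from directed
Steiner tree and orienteering~\cite{CCCDGGL99,CP05}. Trees of bounded depth and the
flow viewpoint come from~\cite{BCG09,CCK09}, and weighting paths by marginal values
follows~\cite{BMR24}. The third step is inspired by the top-to-bottom pruning and
the local congestion of~\cite{BR23}. The first step adapts the clustering of Bansal
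and Sviridenko~\cite{BS06}, the bucket rounding of Shmoys and Tardos~\cite{ST93},
and the round-or-cut method~\cite{CFLP00}, and it raises bids in the spirit of
auction algorithms~\cite{Ber88}.

\paragraph{Further related work.}
Chen, Feng, Hu, Li, and Zhang~\cite{CFHLZ26} gave a polynomial-time
$O(\sqrt{|P|})$-approximation for submodular valuations, which extends to
subadditive valuations with demand queries. This matches the integrality gap of the
configuration LP~\cite{BS06}. Gaps for lifted relaxations were shown by
Bamas~\cite{Bam24}.

More is known in the restricted assignment case. For additive valuations it has
constant approximations~\cite{AKS17}, and the gap of the configuration LP is at most
$3.4$~\cite{BH26}. For submodular valuations the ratio $O(\log\log n)$ is
known~\cite{BGR21}. Identical submodular valuations admit a
$5/2$-approximation~\cite{Boe26}. Finally, a ratio better than $2$ for makespan on
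unrelated machines would give a constant ratio for the additive Santa Claus
problem~\cite{BLMRS24}.

\section{Algorithmic framework}
This section defines the forests on which all our algorithms operate and states the
supply problem. Section~\ref{sec:reduction} contains the reduction to it,
Section~\ref{sec:greedy} solves it at full depth, and Section~\ref{sec:depth}
reduces the depth.

We use two algorithms from~\cite{GLS88}. First, a submodular function given by value
queries can be minimized in polynomial time. Second, given a separation oracle for a
polytope in $\R^N$ that is defined by inequalities of encoding length at most
$\varphi$, the ellipsoid method finds a point of the polytope or asserts that it is
empty, using $\mathrm{poly}(N,\varphi)$ steps and oracle calls.

\subsection{Forests in the exchange graph}

\paragraph{Parameters.}
Let $m_0$ be the least power of two with $m_0\ge h$. As long as $m_s>1$, let
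$m_{s+1}$ be the least power of two with $m_{s+1}\ge\log_2m_s$. Then
$2m_{s+1}\le m_s\le2^{m_{s+1}}$ and $m_{s+1}<2\log_2m_s$. The sequence therefore ends
with $m_S=1$ for some $S=O(\log^*h)$. We set
\[
 B=10^4\cdot8^S,\quad \mu^*=32^{2S+1}B^2,\quad \Gamma=32(\mu^*)^2,\quad
 k=\lceil n^{1/h}\rceil,\quad
 \delta=\min\Bigl\{\frac1{4k},\frac1{2^{13}\mu^*}\Bigr\}.
\]
The numbers $B,\mu^*,\Gamma$ are $2^{O(S+1)}$, and in particular $n^{O(1)}$.

Except in the proof of Theorem~\ref{thm:main}, we assume $\OPT\ge1$. A resource $r$
is \emph{big} for $p$, and $(p,r)$ is a \emph{big pair}, if $f_p(\{r\})\ge\delta$.
Fix an optimal allocation, and let $U^*$ be the set of players whose bundle contains
no resource that is big for them. This set is used only in the analysis.

\paragraph{Orientations.}
Let $\sigma$ be a matching of big pairs. Its \emph{exchange graph} $G$ has vertex
set $P\cup R\cup\{\bot\}$. A big pair $(p,r)$ gives the arc $p\to r$ if it belongs
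to $\sigma$ and the arc $r\to p$ otherwise. There is also an arc $\bot\to r$ for
every unmatched resource $r$. Thus every resource has in-degree one.

An \emph{orientation} is a digraph obtained from $G$ by reversing some arcs. For two
orientations let
\[
 \dist(D,D')=\tfrac12\sum_u\bigl|\deg^+_D(u)-\deg^+_{D'}(u)\bigr| .
\]
This satisfies the triangle inequality. Reversing a directed path moves an
orientation by distance at most one, regardless of the length of the path.

\paragraph{Forests.}
Let $\Theta$ be the set of integer powers of $16$ in $[n^{-h},300n]$. A \emph{node}
$v$ has a weight $w(v)\in\Theta$ and a vertex $p(v)\in P\cup\{\bot\}$. It is
\emph{free} if $p(v)=\bot$. A node that is not free may own \emph{slots}. It is
\emph{inner} if it does and \emph{open} otherwise. A slot $e$ of $v$ has a resource
$r(e)$ and a weight $w(e)\in\Theta$ with
\[
 w(v)/n\le w(e)\le w(v)/256 .
\]
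A slot is \emph{intact} or \emph{broken}. An intact slot $e$ has a \emph{child},
which is a node $u$ with $w(u)=w(e)$, and a \emph{path} from $p(u)$ to $r(e)$. A
broken slot has neither. Every node is the child of at most one slot. Since weights
decrease, this defines a forest. The depth of a slot is the depth of its owner, and
roots have depth $0$. Players and resources may occur many times in a forest.

For a set $C$ of slots, $w(C)$ is its total weight and $r(C)$ its set of resources.
For $\mu\ge1$, an inner node $v$ is \emph{$\mu$-full} if its set $E$ of slots,
including the broken ones, satisfies
\begin{gather}
 \mu\,w(v)\le w(E)\le2\mu\,w(v),\label{eq:size}\\
 w(C)\le\frac{\Gamma}{\mu}\,w(v)\,f_{p(v)}(r(C))\qquad\text{for all }C\subseteq E.
 \label{eq:valid}
\end{gather}
Such a node has at most $2\mu n$ slots. In a tree with root $v$ whose inner nodes are
$\mu$-full, the slots of depth $d$ weigh at most $(2\mu)^{d+1}w(v)$ in total.

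\paragraph{Relinking.}
A \emph{group} is a set $E$ of intact slots of equal weight. It is \emph{routed in}
an orientation $D$ if its paths are arc-disjoint directed paths of $D$. In this case
$D[E]$ denotes $D$ with these paths reversed. We use the following flow arguments
throughout. Their proofs are in Appendix~\ref{app:flow}.

\begin{lemma}\label{lem:flow}
Let $E$ be a group and let $D,D'$ be orientations.
\begin{enumerate}
 \item[(a)] \emph{Merging.} Suppose that, starting from $D$, the paths of $E$ can be
 reversed one after the other, each being a directed path at its turn. Then we can
 permute the children of $E$ and choose new paths so that $E$ is routed in $D$. This
 applies in particular to $E=E_1\cup E_2$ with $E_1$ routed in $D$ and $E_2$ routed
 in $D[E_1]$.
 \item[(b)] \emph{Relinking.} If $E$ is routed in $D$, we can break at most
 $\dist(D,D')$ of its slots and route the others in $D'$, giving them distinct
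 children from among the former children of $E$.
 \item[(c)] Suppose that $D$ changes over time and that $E$ is initially empty and
 changes by slots joining and leaving, by merging, and by relinking. Along any
 sequence of moments, beginning with the initial one, at which $E$ is routed in $D$,
 the total distance travelled by $D[E]$ is at most that travelled by $D$ plus twice
 the number of times a slot joins $E$.
\end{enumerate}
The operations in (a) and (b) take polynomial time.
\end{lemma}

Children that are left over after relinking are deleted with their subtrees. Neither
operation changes the slots owned by a remaining node, so both preserve fullness. A
routed group stays routed when slots leave it. For a family
$(D_\theta)_{\theta\in\Theta}$ that changes over time, its \emph{movement} is the sum
over $\theta$ of $\theta$ times the total distance travelled by $D_\theta$.

\subsection{The supply problem}
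Fix an exchange graph $G$. An \emph{$(\ell,\mu,\Lambda)$-supplier} is a data
structure that interacts with a client. The client controls orientations
$D_{d,\theta}$ for $0\le d<\ell$ and $\theta\in\Theta$, all initially equal to $G$.
The supplier maintains a set of \emph{offers}, which the client sees as open nodes.
Initially there is one \emph{root offer} $(p,\theta)$, with vertex $p$ and weight
$\theta$, for each $p\in P$ and each $\theta\in\Theta$ with $\theta\ge1$. The client
has two operations.
\begin{itemize}
 \item \Move{} replaces the orientations $D_{d,\theta}$ by arbitrary orientations
 $D^{\mathrm{new}}_{d,\theta}$. Its \emph{cost} is
 \[
  \sum_{d,\theta}(4\mu)^{-(d+1)}\,\theta\,
  \dist(D_{d,\theta},D^{\mathrm{new}}_{d,\theta}).
 \]
 \item $\Expand(v)$ uses up an offer $v$, at cost $w(v)$. The supplier must return a
 tree with root $v$, height at most $\ell$, no broken slots, and $\mu$-full inner
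 nodes. Its slots of depth $d$ and weight $\theta$ must be routed in $D_{d,\theta}$.
 All its open nodes must have depth $\ell$, and they become new offers. The
 orientations do not change.
\end{itemize}
At the start and at the end of each operation, the supplier may \emph{withdraw}
offers. The \emph{loss} from withdrawing $v$ is $w(v)$ if $v$ is not a root offer. It
is $B\,w(v)$ for a root offer of a player in $U^*$, and zero for other root offers.
We require that, for every client and after every operation,
\[
 \text{total loss}\ \le\ \Lambda\cdot\text{total cost}.
\]
A supplier is \emph{efficient} if it is deterministic and handles $t\ge1$ operations
in time $(tn^h)^{O(1)}$.

The next theorem is the reduction, which is proved in Section~\ref{sec:reduction}.

\begin{theorem}\label{thm:reduction}
Given an efficient $(1,B,8^S)$-supplier for every exchange graph, one can find an
allocation of value at least $\min\{\delta,B/(64\Gamma)\}$ in time $n^{O(h)}$.
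\end{theorem}

Sections~\ref{sec:greedy} and~\ref{sec:depth} construct the supplier.

\begin{theorem}\label{thm:supplier}
For every exchange graph there is an efficient $(1,B,8^S)$-supplier.
\end{theorem}

Together they give our result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\OPT>0$. The largest singleton value $a$ in the optimal bundle of a
worst-off player satisfies $a\le\OPT\le na$. Hence one of the numbers
$\eta=2^if_p(\{r\})$ with $0\le i\le\log_2n$ satisfies $\eta\le\OPT\le2\eta$. For each
positive number of this form, divide all valuations by $\eta$ and run the algorithm
of Theorems~\ref{thm:reduction} and~\ref{thm:supplier}. Abort a run if it fails or
exceeds its time bound, and return the best allocation found. The ratio is at most
\[
 2\max\{4k,\ 2^{13}\mu^*,\ 64\Gamma/B\}=O(n^{1/h})+2^{O(\log^*h)} .
\]
The two special cases are $h=\lceil\log_2n\rceil$ and, for large $n$,
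$h=\lceil\log n/(\epsilon\log\log n)\rceil$.
\end{proof}

\section{Reduction to the supply problem}\label{sec:reduction}
Let $\mathcal Y$ be the polytope of non-negative vectors $(x,y)$, indexed by players
and by big pairs, such that
\[
 x_p+\sum_ry_{pr}=1\quad\forall p\in P,\qquad\sum_py_{pr}\le1\quad\forall r\in R .
\]
Let $\sigma^*$ match each player outside $U^*$ to a big resource in its optimal
bundle. The indicator vectors of $U^*$ and $\sigma^*$ form a point
$(x^*,y^*)\in\mathcal Y$. Given any point of $\mathcal Y$, we will either find a good
allocation or separate the point from $(x^*,y^*)$.

\subsection{From fractional matchings to teams}
We begin with the clusters of Bansal and Sviridenko~\cite{BS06} and split them at a
centroid. A player left unmatched can then obtain two big resources, which gives us
room to resolve conflicts later.

\begin{lemma}\label{lem:teams}
Given $(x,y)\in\mathcal Y$, we can compute in polynomial time a matching $\sigma$ of
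big pairs and disjoint sets of players, called \emph{teams}, with the following
properties.
\begin{enumerate}
 \item Every team $Q$ satisfies $x(Q)\ge1/8$.
 \item Given a set $U\subseteq P$ that meets every team, we can assign resources,
 each at most once, so that every player outside $U$ gets a big resource, and gets
 two if it is unmatched in $\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
By cancelling cycles, make the support of $y$ a forest without changing the sum at
any vertex. Ignore isolated resources and root every tree at a player. For each
resource with children, keep the edge to a child with the largest $y$-value and cut
the edges to the other children. Every cut edge has value at most $1/2$. In each
resulting component, the top vertex is a player, and no other player has lost an
edge.

Consider a component with $t$ players. Its resources of degree two can be viewed as
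the $t-1$ edges of a tree on these players. We will select a player $p_0$, and
$\sigma$ matches every other player to the first edge on its way to $p_0$.

If the component has a resource of degree one, let $p_0$ be its neighbor, match the
two, and create no team. Otherwise the total $x$-value $\xi$ of the component
satisfies $t-\xi\le(t-1)+1/2$, so $\xi\ge1/2$. Choose $p_0$ so that each branch of the
tree at $p_0$ has $x$-value at most $\xi/2$, and leave $p_0$ unmatched. If
$x_{p_0}\ge\xi/4$, create the team $\{p_0\}$. If not, collect branches in order of
non-increasing value until their value reaches $\xi/4$. It is then at most $\xi/2$, so
the remaining branches also have value at least $\xi/4$. The two collections form two
teams.

For the second property, start from $\sigma$. An unmatched player outside $U$ is the
player $p_0$ of a component with two teams. Pick a member of $U$ in each of them.
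Their paths to $p_0$ are edge-disjoint, and we pass every resource on these paths to
its endpoint closer to $p_0$.
\end{proof}

\subsection{From covers to allocations}
Let $G$ be the exchange graph of this matching $\sigma$. A \emph{cover} is a forest
without broken slots and without open nodes such that
\begin{enumerate}
 \item every team contains the player of some inner node,
 \item the slots of every inner node $v$ weigh at least $w(v)/16$ and
 satisfy~\eqref{eq:valid} with $\mu=B$, and
 \item starting from $G$, the paths of all slots can be reversed one after the other.
\end{enumerate}

\begin{lemma}\label{lem:cover}
A cover can be turned into an allocation of value at least
$\min\{\delta,B/(64\Gamma)\}$ in polynomial time.
\end{lemma}
\begin{proof}
Let $U$ be the set of players of inner nodes, and let $H$ result from reversing all
paths. Paths start in $U\cup\{\bot\}$ and end in $R$. The in-degree of a resource $r$
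in $H$ is therefore one minus the number of slots with resource $r$. In particular,
different slots have different resources. A player outside $U$ that is matched in
$\sigma$ still has out-degree one in $H$. The heads of these arcs are distinct, are
big for the respective players, and belong to no slot.

For each $q\in U$ choose one inner node $v_q$ with player $q$. Sort its slots by
non-increasing weight and form consecutive pairs, ignoring a possible last single
slot. Consider a bipartite multigraph with these pairs and the players outside $U$
on the left and the resources on the right. Join each pair to its two resources. Join
each player outside $U$ to the head of its outgoing arc in $H$, if it has one, and to
the resources it gets in Lemma~\ref{lem:teams}. Left degrees are at least two and
right degrees at most two. By Hall's theorem, some matching covers the left side.

In this matching every player outside $U$ gets a big resource. A player $q\in U$ gets
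one slot from each of its pairs. By the ordering, these weigh at least half as much
as all slots of $v_q$ other than the heaviest, which is at least
$\frac12(\frac1{16}-\frac1{256})w(v_q)\ge w(v_q)/64$. By~\eqref{eq:valid}, their value
is at least $B/(64\Gamma)$.
\end{proof}

\subsection{From a supplier to a cover}

\begin{lemma}[Auction]\label{lem:auction}
Given $(x,y)\in\mathcal Y$ and an efficient $(1,B,8^S)$-supplier for $G$, we can find
in time $n^{O(h)}$ either a cover or a linear inequality that is satisfied by $x^*$
and violated by $x$. Its coefficients are integers of magnitude $O(n)$.
\end{lemma}
\begin{proof}
We maintain a forest, initially empty, whose intact slots are \emph{active} or in
\emph{reserve}. The child of an active slot is inner or free. The child of a reserve
slot is an offer or free. Let $A_\theta$ and $E_\theta$ be the active and the reserve
slots of weight $\theta$. Put $H_\theta=G$ for the largest $\theta\in\Theta$. For all
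$\theta\in\Theta$ we maintain that
\begin{itemize}
 \item $A_\theta$ is routed in $H_\theta$, and we define
 $H_{\theta/16}=H_\theta[A_\theta]$;
 \item $E_\theta$ is routed in $H_{\theta/16}$, and the supplier's orientation
 $D_{0,\theta}$ is $H_{\theta/16}[E_\theta]$.
\end{itemize}
Whenever we expand an offer, we merge its new slots into the reserve groups by
Lemma~\ref{lem:flow}(a). Every team $Q$ has a \emph{bid} $\theta_Q$, initially $1$. We
apply the following steps in any order.
\begin{enumerate}
 \item Suppose no root of the forest belongs to the team $Q$. If some root offer
 $(q,\theta_Q)$ with $q\in Q$ is available, expand it and make it a root; the bid is
 \emph{used}. Otherwise the bid is \emph{skipped}. In both cases multiply $\theta_Q$
 by $16$.
 \item Suppose the active slots of an inner node $v$ weigh less than $w(v)/16$. If
 $v$ has a reserve slot $e$, expand the child of $e$ unless it is free, and
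 \emph{activate} $e$ by merging it into $A_{w(e)}$. Otherwise $v$ \emph{dies}: delete
 its subtree and break the slot above it, if there is one.
\end{enumerate}
After each step we restore the invariants. Relink the groups $A_\theta$ to the current
$H_\theta$ in order of decreasing weight. Relinking deletes only lighter slots, so it
does not disturb the groups already treated. Then relink the groups $E_\theta$, call
\Move{}, and break all reserve slots whose child has been withdrawn, deleting these
children. Repeat this until no such slot is found.

Let $K$ be the sum of the skipped bids. We stop when $K\ge n$ or when no step applies.
In the latter case the roots and the active slots form a cover, whose paths can be
reversed in order of decreasing weight.

\paragraph{Bounding the activity.}
Consider the end of any step and write $\Lambda=8^S$. Let $X_0$ be the sum of the used
bids, $X$ the weight of all slots activated so far, and $N=X_0+X$. The expanded nodes
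weigh at most $N$, so all slots ever created weigh at most $2BN$.

By Lemma~\ref{lem:flow}(c), the distance travelled by $H_\theta$ is at most twice the
number of activated slots heavier than $\theta$. The family $(H_\theta)$ thus has
movement at most $2X\sum_{i\ge1}16^{-i}=2X/15$. In the same way, $(H_{\theta/16})$ has
movement at most $2X/15+2X\le3N$, and $(D_{0,\theta})$ has movement at most $3N+4BN$.
Our total cost is at most $N+(3N+4BN)/(4B)\le3N$. Hence
\begin{equation}\label{eq:loss}
 \text{total loss}\le3\Lambda N .
\end{equation}

Let $\Delta$ be the weight of the nodes that died. Every slot of such a node was
activated, or was broken while in reserve by a relinking or a withdrawal. Since the
nodes are $B$-full,
\[
 B\Delta\le X+3N+3\Lambda N\le7\Lambda N,\qquad\text{so}\qquad\Delta\le N/1000 .
\]
Just before the last activation at a node $v$, its active slots weigh less than
$w(v)/16$. So the weight ever activated at $v$ is at most $w(v)/8$ plus the weight of
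its slots that broke while active. Active slots break only by relinking or by the
death of their child. Therefore
\[
 X\le N/8+2X/15+\Delta\le N/2,\qquad\text{so}\qquad N\le2X_0 .
\]
Every bid after the first of a team is $16$ times the previous one, and it is
processed only if the previous one was skipped or was used for a root that died. This
gives $X_0+K\le n+16(K+\Delta)$. With $\Delta\le X_0/500$ we conclude
\begin{equation}\label{eq:activity}
 X_0\le17\max\{n,K\},\qquad N\le34\max\{n,K\}.
\end{equation}

Before each step we have $K<n$, so by induction all bids are at most $16\cdot17n$ and
belong to $\Theta$. Consequently $K,N=O(n)$ throughout. As weights are at least
$n^{-h}$, there are $n^{O(h)}$ steps and slots. Each repetition while restoring the
invariants breaks a slot, so the total time is $n^{O(h)}$.

\paragraph{The separating inequality.}
Suppose we stop with $K\ge n$. Let $z_q$ be the sum of the skipped bids of the team
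containing $q$, and $z_q=0$ if there is no such team. By Lemma~\ref{lem:teams},
$z^Tx\ge K/8$. When $Q$ skips a bid $\theta$, all root offers $(q,\theta)$ with
$q\in Q$ have been withdrawn. So $B\cdot z^Tx^*$ is at most the total loss, and
by~\eqref{eq:loss} and~\eqref{eq:activity},
\[
 z^Tx^*\le3N/10^4\le102K/10^4<K/16 .
\]
Thus $x^*$ satisfies the inequality $16z^Tx'\le K$ in the variables $x'$, and $x$ does
not.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Run the ellipsoid method on $\mathcal Y$. Answer a query outside $\mathcal Y$ with a
violated constraint. For a query inside, apply Lemmas~\ref{lem:teams}
and~\ref{lem:auction}, and either return the inequality or stop with a cover. If the
method outputs a point, query it as well. Suppose no cover is found within the
polynomial bound on the number of calls. All answers are then valid for the polytope
defined by $\mathcal Y$ and the returned inequalities. This polytope contains
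$(x^*,y^*)$, yet the method has found none of its points, a contradiction. So we find
a cover and apply Lemma~\ref{lem:cover}.
\end{proof}

\section{Solving the supply problem at full depth}\label{sec:greedy}
The goal of this section is the following statement.

\begin{lemma}\label{lem:base}
For every exchange graph there is an efficient $(m_0,32^{2S}B,1)$-supplier.
\end{lemma}

\subsection{The recursive greedy algorithm}
We describe the algorithm in a generality that also serves Section~\ref{sec:depth}. A
\emph{layout} is a rooted tree whose vertices we call \emph{stations}. A tree of nodes
is \emph{placed} on a layout if each non-free node has a station, the root is at the
root station, and non-free children of a node at station $a$ are at children of $a$.
The intact slots of weight $\theta$ whose owners are at $a$ form the \emph{group
$(a,\theta)$}. Merging or relinking such a group preserves the placement.

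\paragraph{Input and output.}
The input consists of a layout $\mathcal A$ of height $L\le2h$ with $n^{O(1)}$
stations, orientations $D_{a,\theta}$ for the stations of depth less than $L$, integers
$\mu_0,\dots,\mu_{L-1}\in[1,\mu^*]$, an open node $v$, and $n^{O(h)}$ further open nodes
called \emph{tokens}. Each token has a prescribed station other than the root.

A \emph{solution} is a tree with root $v$, placed on $\mathcal A$ and without broken
slots, with the following properties. Each inner node has some depth $d<L$ and is
$\mu_d$-full. The open nodes are distinct tokens at their prescribed stations. Each
group $(a,\theta)$ is routed in $D_{a,\theta}$.

\paragraph{Witnesses.}
Let $\mathcal B$ be a layout in which each station has at most two children, and let
$\phi:\mathcal B\to\mathcal A$ preserve the root and the parent relation. A tree $W$
with root $v$ that is placed on such a layout $\mathcal B$ is a \emph{witness} if
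\begin{enumerate}
 \item[(W1)] each inner node has some depth $d<L$ and is $\nu$-full for some
 $\nu\ge32\mu_d$,
 \item[(W2)] the open nodes are distinct tokens, and a token at $b$ has the prescribed
 station $\phi(b)$, and
 \item[(W3)] each group $(b,\theta)$ is routed in $D_{\phi(b),\theta}$.
\end{enumerate}
Let $\omega_d=\prod_{i<d}(8\mu_i)^{-1}$. A node $u$ of depth $d$ has \emph{scaled
weight} $\hat w(u)=\omega_dw(u)$, and a slot $e$ of depth $d$ has scaled weight
$\hat w(e)=\omega_{d+1}w(e)$. So a slot and its child have the same scaled weight. The
\emph{damage} of a tree or subtree is the total scaled weight of its broken slots.

\begin{lemma}[Greedy]\label{lem:greedy}
There is an algorithm with running time $n^{O(h)}$ that either returns a solution or
fails. It does not fail if a witness of damage at most $w(v)$ exists.
\end{lemma}

The algorithm is not given the witness. In its analysis we need a form of the
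augmentation property of polymatroids, which is proved in
Appendix~\ref{app:exchange}.

\begin{lemma}\label{lem:exchange}
Let $g:2^R\to\R_{\ge0}$ be monotone and submodular with $g(\emptyset)=0$. Let $E,E^*$
be disjoint sets of slots with $w(C)\le g(r(C))$ for all $C\subseteq E$ and
$2w(C)\le g(r(C))$ for all $C\subseteq E^*$. Call $e\in E^*$ \emph{blocked} if
$w(C)>g(r(C))$ for some $C\subseteq E\cup\{e\}$. Then the blocked slots weigh at most
$w(E)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:greedy}]
We call $\Grow(v)$, which works on copies of the orientations. For a node $u$ at a
station $a$ of depth $i<L$, the procedure $\Grow(u)$ repeats the following iteration
until the slots of $u$ weigh at least $\mu_iw(u)$.

Go through all \emph{candidates}. A candidate consists of a new slot $e$ for $u$ and a
child $u'$ that is free or lies at a child station of $a$. Reject it unless the slots
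of $u$ together with $e$ satisfy~\eqref{eq:valid} for $\mu=\mu_i$ and the current
$D_{a,w(e)}$ contains a path from $p(u')$ to $r(e)$. Otherwise reverse such a path.
Accept the candidate if $u'$ is free, or if an unused token has the vertex, weight, and
station of $u'$, in which case we use this token as $u'$. In the remaining case, accept
it if $i+1<L$ and $\Grow(u')$ succeeds. If a candidate is not accepted, undo everything
done for it. The iteration ends at the first acceptance. If there is none, $\Grow(u)$
fails.

Condition~\eqref{eq:valid} is tested by submodular minimization. A call has $n^{O(1)}$
iterations with $n^{O(1)}$ candidates each, which gives the running time. A successful
call makes $u$ a $\mu_i$-full node, as the last slot weighs at most $w(u)/256$. If
$\Grow(v)$ succeeds, we apply Lemma~\ref{lem:flow}(a) to every group and obtain a
solution.

We prove the following claim by downward induction on $i$. Suppose that, at the start
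of $\Grow(u)$, some tree $W$ satisfies (W1)--(W3) for the current orientations and
unused tokens. Suppose that its root is an inner node with the vertex and weight of $u$
and lies at a station $b$ with $\phi(b)=a$, depths being those of the stations. If $W$
has damage at most $\hat w(u)$, then the call succeeds.

Consider the start of an iteration, and the slots created and not undone since the
start of the call. The slots of a new node $u'$ of depth $d$, and likewise those of
$u$, have scaled weight at most $\omega_{d+1}\cdot2\mu_dw(u')=\hat w(u')/4$. So the new
slots of depth $i+j$ have scaled weight at most $4^{-(j+1)}\hat w(u)$.

Now update $W$. Delete each token that has been used and break the slot above it. Then
relink all groups to the current orientations. A new slot of depth $i+j$ uses at most
one token and moves one orientation by distance at most one. At most $2^j$ groups of
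$W$ are routed in this orientation, because $b$ has at most $2^j$ descendants at
distance $j$. Hence the new slot accounts for at most $2^j+1\le2^{j+1}$ newly broken
slots, each of its own depth and weight. The updated tree has damage at most
\[
 \hat w(u)+\sum_{j\ge0}2^{j+1}4^{-(j+1)}\hat w(u)=2\hat w(u).
\]

Call a slot $e$ of its root \emph{bad} if it is broken or if the subtree of its child
has damage more than $\hat w(e)$. The bad slots have scaled weight at most $2\hat w(u)$,
that is, weight at most $16\mu_iw(u)$. Apply Lemma~\ref{lem:exchange} with
$g=(\Gamma/\mu_i)w(u)f_{p(u)}$ to the current slots of $u$ and the slots of the root of
$W$. Its hypothesis holds by (W1), so the blocked slots weigh less than $\mu_iw(u)$.
Since the root of $W$ has slots of weight at least $32\mu_iw(u)$, one of them is
neither bad nor blocked.

This slot and its child define a candidate that passes both initial tests. If the child
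is free or an unused token, the candidate is accepted when it is tried. Otherwise the
subtree of the child satisfies the hypothesis of the claim, since reversing a path at
$a$ does not affect deeper stations. By induction the candidate is again accepted when
it is tried. So no iteration fails, which proves the claim and the lemma.
\end{proof}

\subsection{Witnesses from the optimal allocation}
The optimal allocation provides witnesses for all root offers of $U^*$ at once.

\begin{lemma}\label{lem:opt}
For every exchange graph $G$ there is a forest of height at most $h$ whose roots are
the root offers of the players in $U^*$. It has no broken slots and no open nodes, and
its inner nodes are $\mu^*$-full. For all $d$ and $\theta$, the slots of depth $d$ and
weight $\theta$ in the entire forest are routed in $G$.
\end{lemma}
\begin{proof}
Let $R_q$ be the optimal bundle of $q\in U^*$. A resource $r\in R_q$ is not covered by
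$\sigma^*$. It is therefore an end of a path component of $\sigma\triangle\sigma^*$,
possibly a single vertex. The other end is a player in $U^*$ or a resource unmatched in
$\sigma$. Read towards $r$, this is a directed path in $G$, and in the second case we
prepend the arc from $\bot$. We call the first vertex the \emph{origin} of $r$. All
other resources in the component are covered by $\sigma^*$. So these paths are disjoint
except at $\bot$, and every player is the origin of at most one resource.

We first bound the depth, by a variant of the pruning in~\cite{BCG09}. Let $U_0=U^*$,
and let $U_{i+1}$ consist of those $q\in U_i$ for which at least $k$ resources of $R_q$
have their origin in $U_i$. Then $|U_{i+1}|\le|U_i|/k$, and $U_h=\emptyset$ because
$|P|<k^h$. For $q\in U_i\setminus U_{i+1}$, remove from $R_q$ all resources with origin
in $U_i$. This lowers its value by at most $k\delta\le1/4$. Afterwards, moving from a
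player to the origin of one of its resources reaches $\bot$ within $h$ moves.

Order the remaining resources of $R_q$ and let $a_r$ be the marginal value of $r$ given
its predecessors. Then $a_r<\delta$, the sum of these values is at least $3/4$, and
$\sum_{r\in C}a_r\le f_q(C)$ for all $C\subseteq R_q$ by submodularity. Remove the
resources with $a_r<1/(4n)$, which leaves a sum of at least $1/2$. Let $\rho_r$ be the
largest power of $16$ not exceeding $32\mu^*a_r$. Then $1/n\le\rho_r\le1/256$ and
$\sum_{r\in R_q}\rho_r\ge\mu^*$. Remove further resources until this sum lies in
$[\mu^*,2\mu^*]$.

Starting from the roots, give each node $u$ with player $q$ one slot for every
$r\in R_q$. The slot has weight $\rho_rw(u)$ and the path constructed above, and the
vertex of its child is the origin of $r$. The height is at most $h$, so all weights lie
in $\Theta$. Inner nodes are $\mu^*$-full because $\Gamma/\mu^*=32\mu^*$.

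Finally, a slot is determined by its resource, depth, and weight. Indeed, the resource
determines the player of the owner, and this player is the origin of at most one
resource. Repeating this recovers all players and resources up to the root, and the
weight of the slot then determines the weight of the root. Thus slots of equal depth
and weight have distinct resources, and their paths are arc-disjoint.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Let $\mu=32^{2S}B$, so that $\mu^*=32B\mu$. At the start and after each operation, run
the algorithm of Lemma~\ref{lem:greedy} for every remaining root offer. Use a path of
height $m_0$ as the layout, the client's orientations, no tokens, and $\mu_d=B\mu$ for
all $d$. Withdraw the offer if the algorithm fails, and store the solution otherwise.
To answer $\Expand(v)$, take the stored tree and remove slots with their subtrees until
all inner nodes satisfy~\eqref{eq:size} for $\mu$. They are then $\mu$-full. No new
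offers arise, and the supplier is efficient.

For the analysis, maintain the forest of Lemma~\ref{lem:opt}. At each \Move{}, relink
its slots of depth $d$ and weight $\theta$ to the new $D_{d,\theta}$. Every tree then
remains a witness for its root. Since $\omega_{d+1}=(8B\mu)^{-(d+1)}$, the damage
created is at most $1/B$ times the cost of the \Move{}. When a root offer $v$ of a
player in $U^*$ is withdrawn, its tree has damage more than $w(v)$ by
Lemma~\ref{lem:greedy}, and we delete the tree. Each broken slot is deleted at most
once. So these offers weigh at most $1/B$ times the total cost, and the loss is at most
the cost.
\end{proof}

\section{Reducing the depth of a supplier}\label{sec:depth}
It remains to shorten the trees that a supplier returns. Write $\mu'=32\mu$ and
$\mu''=32^2\mu$.

\begin{lemma}\label{lem:depth}
Let $m\le2h$ be a multiple of $\ell$ with $2\le m/\ell\le2^\ell$, and let
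$\mu,\Lambda\ge1$ be integers with $\mu''\le\mu^*$. From an $(m,\mu'',\Lambda)$-supplier
one can construct an $(\ell,\mu,8\Lambda)$-supplier.
\end{lemma}

We call the given supplier \emph{old}. The natural plan is to cut its trees into
$m/\ell$ blocks of $\ell$ levels and to store each block until it is requested. The
difficulty is that a single \Move{} can damage all $m/\ell$ kinds of blocks. We therefore
reroute each block one request before it is needed, so that its slots of depth $d$ form
only $2^d$ groups per weight. The full multiplicity then appears only $\ell$ levels below
an offer, where damage is heavily discounted.

\begin{proof}
We omit the index $\theta$, so each statement about groups and orientations is meant for
every weight. The client's orientations are $D_0,\dots,D_{\ell-1}$. Fix distinct strings
$c_1,\dots,c_{m/\ell}\in\{0,1\}^\ell$. For $j=i\ell+d$ with $1\le i<m/\ell$ and
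$0\le d<\ell$, let $\alpha(j)$ be the prefix of length $d$ of $c_{i+1}$.

\paragraph{The inventory.}
We store a forest called the \emph{inventory}, which is initially empty. Our offers are
its roots, together with some offers of the old supplier that we call \emph{forwarded}.
All root offers are forwarded. Each non-free node of the inventory is labelled by a
binary string of length less than $\ell$ or by an integer in $[2\ell,m]$. Let $E_\alpha$
and $E_j$ be the groups of intact slots whose owners have label $\alpha$ and $j$. Note
that $E_j=\emptyset$ for $j<2\ell$. Between operations the following invariants hold.
\begin{enumerate}
 \item[(I1)] Roots are labelled by the empty string. A node with a string label $\alpha$
 is $\mu'$-full. If $|\alpha|<\ell-1$, its non-free children have label $\alpha0$ or
 $\alpha1$. If $|\alpha|=\ell-1$, each of them has a label $i\ell$ with
 $c_i\in\{\alpha0,\alpha1\}$. A node with an integer label $j<m$ is $\mu''$-full, and its
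 non-free children have label $j+1$. Nodes with label $m$ are offers of the old supplier.
 \item[(I2)] The group $E_\alpha$ is routed in $D_{|\alpha|}$, and we put
 $D'_\alpha=D_{|\alpha|}[E_\alpha]$. For $\ell\le j<m$, the group $E_j$ is routed in
 $D'_{\alpha(j)}$. The orientations of the old supplier are
 \[
  D''_j=D_j\quad(j<\ell),\qquad D''_j=D'_{\alpha(j)}[E_j]\quad(\ell\le j<m).
 \]
 \item[(I3)] The broken slots in the tree of a root $v$ have total price at most
 $w(v)/2$. Here the \emph{price} of a slot $e$ is $(8\mu)^{-(d+1)}w(e)$ if its owner has a
 string label of length $d$. If its owner has a label $i\ell+d$ with $0\le d<\ell$, the
 price is $\tau_dw(e)$, where
 \[
  \tau_d=(8\mu)^{-\ell}(8\mu')^{-(d+1)} .
 \]
\end{enumerate}
Merging or relinking one of these groups preserves (I1) and changes no label.

\paragraph{Clean-up.}
At the start and at the end of every operation we run the following pass. We repeat it
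until its last two steps leave the inventory unchanged.
\begin{enumerate}
 \item Relink each $E_\alpha$ to the current $D_{|\alpha|}$. Then relink each $E_j$ to the
 current $D'_{\alpha(j)}$. The latter does not affect any $E_\alpha$.
 \item Call \Move{} on the old supplier with the current orientations $D''_j$.
 \item Treat all offers that the old supplier has newly withdrawn. If such an offer is
 forwarded, withdraw it. If it is in the inventory, delete it and break the slot above it.
 \item Withdraw every root that violates (I3) and delete its tree.
\end{enumerate}
Every pass but the last deletes a node, and afterwards all invariants hold. A \Move{} of
our client requires nothing beyond this clean-up.

\paragraph{Expanding an offer.}
If $v$ is a root of the inventory, let $F$ be its tree. If $v$ is forwarded, obtain $F$ by
expanding $v$ in the old supplier, and postpone any withdrawals to the clean-up. In this
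case label the non-free nodes of depth $j<\ell$ by the prefix of length $j$ of $c_1$, and
those of depth $j\ge\ell$ by $j$.

In both cases let $W$ be $F$ cut off at depth $2\ell$, so that the nodes of this depth lose
their slots. The open nodes of $W$ are its non-free nodes of depth $2\ell$ and its nodes of
depth $\ell$ with label $m$. They are the tokens.

Let $\mathcal B$ be the binary tree of all strings of length at most $\ell$, with a path of
$\ell$ further stations attached below each $c_i$ with $i<m/\ell$. The labels place $W$ on
$\mathcal B$: a node of depth $\ell+d$ with label $i\ell+d$ lies $d$ steps below $c_i$. Let
$\mathcal A$ consist of a path with stations of depth $0,\dots,\ell-1$, followed by the
binary tree of all strings of length at most $\ell$. The map $\phi$ sends a station of depth
at most $\ell$ to the unique station of $\mathcal A$ of this depth. It sends the station $d$
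steps below $c_i$ to the prefix of length $d$ of $c_{i+1}$. The prescribed station of a
token is the image of its station in $W$.

Run the algorithm of Lemma~\ref{lem:greedy} on $\mathcal A$, with $\mu_d=\mu$ for $d<\ell$
and $\mu_d=\mu'$ for $\ell\le d<2\ell$. The path station of depth $d$ gets the orientation
$D_d$. A string $\alpha$ with $|\alpha|<\ell$ gets
\[
 \widetilde D_\alpha=D_{|\alpha|}[E_\alpha\setminus F].
\]
We check that the algorithm succeeds. The tree $W$ satisfies (W1) and (W2), and it
satisfies (W3) at depths less than $\ell$.

If $v$ is forwarded, then $W$ has no broken slots. It also satisfies (W3) at the depths
$\ell\le j<2\ell$, since there $D''_j=D'_{\alpha(j)}=\widetilde D_{\alpha(j)}$.

If $v$ is a root of the inventory, the scaled weights of the slots of $W$ equal their
prices. So $W$ has damage at most $w(v)/2$. Its groups of depth $\ell+d$ are routed in
orientations $D'_\alpha$ with $|\alpha|=d$, and for the analysis we relink them to
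$\widetilde D_\alpha$. These two orientations differ by paths of slots of depth $d$ in $F$,
which weigh at most $(2\mu')^{d+1}w(v)$ over all weights. There are at most $2^\ell$
stations of depth $\ell+d$. The additional damage is therefore at most
\[
 2^\ell\sum_{d<\ell}\tau_d(2\mu')^{d+1}w(v)
 \le(4\mu)^{-\ell}\,w(v)/3\le w(v)/2 .
\]
In both cases a witness of damage at most $w(v)$ exists, and we obtain a solution $T$.

We return $T$ cut off at depth $\ell$, which is a valid answer to $\Expand(v)$. A token of
depth $\ell$ in $T$ becomes a forwarded offer. Every other non-free node of depth $\ell$
becomes a root of the inventory, as follows.

First, keep the subtrees in $F$ of those tokens of depth $2\ell$ that $T$ uses, and discard
the rest of $F$. If $v$ was forwarded, the slots that we keep are new to the inventory.
Those of depth $j\ge2\ell$ are routed in $D''_j=D'_{\alpha(j)}[E_j]$, so we can merge them
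into $E_j$. Second, add the lower half of $T$, with the stations of its inner nodes as their
labels. Its group at $\alpha$ is routed in $\widetilde D_\alpha$, so we can merge it with
$E_\alpha\setminus F$. A token at station $c_{i+1}$ has label $(i+1)\ell$, as (I1) requires.
The groups $E_j$ are still routed in the orientations $D'_{\alpha(j)}$ from before the
operation, and the clean-up relinks them.

\paragraph{Movement.}
Let $M_d$ be the movement of $D_d$ so far. Our total cost is $Z=Z_E+Z_M$, where $Z_E$ is the
weight of the expanded offers and $Z_M=\sum_{d<\ell}(4\mu)^{-(d+1)}M_d$.

The slots that ever join a group $E_\alpha$ with $|\alpha|=d$ have depth $\ell+d$ in a
solution $T$. They weigh at most $(2\mu)^\ell(2\mu')^{d+1}Z_E$. By Lemma~\ref{lem:flow}(c),
the movement of $D'_\alpha$ over all passes is at most
\[
 M'_d=M_d+2(2\mu)^\ell(2\mu')^{d+1}Z_E .
\]
This movement is affordable even if it is charged once for every block:
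\begin{equation}\label{eq:key}
 2^\ell\sum_{d<\ell}\tau_dM'_d
 \le Z_M+2\cdot2^{-\ell}\sum_{d<\ell}4^{-(d+1)}Z_E\le Z .
\end{equation}
The slots that ever join $E_j$ weigh at most $(2\mu'')^{j+1}Z_E$. So for $j=i\ell+d\ge\ell$,
the movement of $D''_j$ is at most $M'_d+2(2\mu'')^{j+1}Z_E$. Moreover
$(4\mu'')^{-(j+1)}\le\tau_d$. By~\eqref{eq:key}, the total cost of our calls to the old
supplier is at most
\[
 Z_E+Z_M+2^\ell\sum_{d<\ell}\tau_dM'_d+2\sum_{j\ge\ell}2^{-(j+1)}Z_E\le4Z .
\]
Its loss is thus at most $4\Lambda Z$.

\paragraph{Loss.}
The roots withdrawn in step 4 weigh at most twice the total price of all slots ever broken
in the inventory, since each such slot is deleted at most once. Relinking the groups
$E_\alpha$ breaks slots of total price at most
\[
 \sum_{d<\ell}2^d(8\mu)^{-(d+1)}M_d\le Z .
\]
By~\eqref{eq:key}, relinking the groups $E_j$ also breaks slots of total price at most $Z$.

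Finally, consider an offer $u$ withdrawn by the old supplier. If it is forwarded, we have
the same loss as the old supplier. If it is in the inventory, it is not a root offer, so the
old supplier loses $w(u)$, while we break one slot of price at most $w(u)/8$. If we have
discarded it, it has no effect. Altogether our loss is at most
$4\Lambda Z+2(Z+Z)\le8\Lambda Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:supplier}]
Start with Lemma~\ref{lem:base} and apply Lemma~\ref{lem:depth} with
$(m,\ell)=(m_s,m_{s+1})$ for $s=0,\dots,S-1$. After $s$ applications we have an
$(m_s,32^{2(S-s)}B,8^s)$-supplier. For $s=S$ this is a $(1,B,8^S)$-supplier.

Suppose it receives $t$ operations. An \Expand{} causes at most one \Expand{} in the
preceding supplier, and a \Move{} causes none. So every supplier in the chain handles at
most $t$ expansions, and its inventory receives $tn^{O(h)}$ nodes and slots in total. Each
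pass of a clean-up makes one call to \Move{}, and each pass but the last deletes a node. The
number of operations therefore grows by an additive term $tn^{O(h)}$ from one supplier to
the preceding one. Apart from these calls, the work consists of runs of the greedy algorithm
and of operations that are polynomial in the size of the inventory. The total time is
$(tn^h)^{O(1)}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS17}
Chidambaram Annamalai, Christos Kalaitzis, and Ola Svensson.
\newblock Combinatorial algorithm for restricted max-min fair allocation.
\newblock {\em ACM Transactions on Algorithms}, 13(3), 2017.

\bibitem{Bam24}
{\'E}tienne Bamas.
\newblock Lift-and-project integrality gaps for Santa Claus.
\newblock arXiv:2406.18273, 2024.

\bibitem{BGR21}
{\'E}tienne Bamas, Paritosh Garg, and Lars Rohwedder.
\newblock The submodular Santa Claus problem in the restricted assignment case.
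\newblock In {\em Proceedings of ICALP}, pages 22:1--22:18, 2021.

\bibitem{BLMRS24}
{\'E}tienne Bamas, Alexander Lindermayr, Nicole Megow, Lars Rohwedder, and Jens
Schl{\"o}ter.
\newblock Santa Claus meets makespan and matroids: Algorithms and reductions.
\newblock In {\em Proceedings of SODA}, pages 2829--2860, 2024.

\bibitem{BMR24}
{\'E}tienne Bamas, Sarah Morell, and Lars Rohwedder.
\newblock The submodular Santa Claus problem.
\newblock arXiv:2407.04824, 2024.

\bibitem{BR23}
{\'E}tienne Bamas and Lars Rohwedder.
\newblock Better trees for Santa Claus.
\newblock In {\em Proceedings of STOC}, pages 1862--1875, 2023.

\bibitem{BS06}
Nikhil Bansal and Maxim Sviridenko.
\newblock The Santa Claus problem.
\newblock In {\em Proceedings of STOC}, pages 31--40, 2006.

\bibitem{BCG09}
MohammadHossein Bateni, Moses Charikar, and Venkatesan Guruswami.
\newblock Maxmin allocation via degree lower-bounded arborescences.
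\newblock In {\em Proceedings of STOC}, pages 543--552, 2009.

\bibitem{Ber88}
Dimitri~P. Bertsekas.
\newblock The auction algorithm: A distributed relaxation method for the assignment
problem.
\newblock {\em Annals of Operations Research}, 14:105--123, 1988.

\bibitem{BD05}
Ivona Bez{\'a}kov{\'a} and Varsha Dani.
\newblock Allocating indivisible goods.
\newblock {\em SIGecom Exchanges}, 5(3):11--18, 2005.

\bibitem{Boe26}
Kimon Boehmer.
\newblock Submodular max-min allocation under identical valuations.
\newblock In {\em Proceedings of SWAT}, 2026. arXiv:2604.12417.

\bibitem{BH26}
Kimon Boehmer and Chien-Chung Huang.
\newblock Integrality gap of 3.4 for Santa Claus: A topology-based analysis.
\newblock arXiv:2611.15392, 2026.

\bibitem{CFLP00}
Robert~D. Carr, Lisa~K. Fleischer, Vitus~J. Leung, and Cynthia~A. Phillips.
\newblock Strengthening integrality gaps for capacitated network design and covering
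problems.
\newblock In {\em Proceedings of SODA}, pages 106--115, 2000.

\bibitem{CCK09}
Deeparnab Chakrabarty, Julia Chuzhoy, and Sanjeev Khanna.
\newblock On allocating goods to maximize fairness.
\newblock In {\em Proceedings of FOCS}, pages 107--116, 2009.

\bibitem{CCCDGGL99}
Moses Charikar, Chandra Chekuri, To-yat Cheung, Zuo Dai, Ashish Goel, Sudipto Guha, and
Ming Li.
\newblock Approximation algorithms for directed Steiner problems.
\newblock {\em Journal of Algorithms}, 33(1):73--91, 1999.

\bibitem{CP05}
Chandra Chekuri and Martin P{\'a}l.
\newblock A recursive greedy algorithm for walks in directed graphs.
\newblock In {\em Proceedings of FOCS}, pages 245--253, 2005.

\bibitem{CFHLZ26}
Yuhang Chen, Yuda Feng, Weijiang Hu, Shi Li, and Ruilong Zhang.
\newblock Santa Claus and weighted Nash social welfare with subadditive valuations.
\newblock arXiv:2611.05229, 2026.

\bibitem{GLS88}
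Martin Gr{\"o}tschel, L{\'a}szl{\'o} Lov{\'a}sz, and Alexander Schrijver.
\newblock {\em Geometric Algorithms and Combinatorial Optimization}.
\newblock Springer, 1988.

\bibitem{ST93}
David~B. Shmoys and {\'E}va Tardos.
\newblock An approximation algorithm for the generalized assignment problem.
\newblock {\em Mathematical Programming}, 62:461--474, 1993.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:flow}}\label{app:flow}
\begin{proof}
Let $\chi_u$ be the unit vector of a vertex $u$. Suppose two orientations satisfy
\[
 \deg^+_{D_1}-\deg^+_{D_2}=\sum_{i=1}^N(\chi_{s_i}-\chi_{t_i}).
\]
Consider the arcs of $D_1$ that are reversed in $D_2$. In this subgraph, out-degree minus
in-degree is the vector above. By flow decomposition, $D_1$ contains $N$ arc-disjoint paths,
possibly of length zero, whose first vertices are the $s_i$ and whose last vertices are the
$t_i$, in some pairing.

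Now let $s_i$ and $t_i$ be the first and last vertices of the paths of $E$, and put
$\beta(E)=\sum_i(\chi_{s_i}-\chi_{t_i})$. Reversing all these paths subtracts $\beta(E)$ from
the vector of out-degrees.

For (a), apply the observation to $D$ and the orientation after all reversals. Give each
slot the path ending at its resource and the child at which this path starts.

For (b), let $\Delta=\dist(D,D')$ and write
$\deg^+_{D'}-\deg^+_D=\sum_{j=1}^\Delta(\chi_{s'_j}-\chi_{t'_j})$. Then
\[
 \deg^+_{D'}-\deg^+_{D[E]}=\beta(E)+\sum_{j=1}^\Delta(\chi_{s'_j}-\chi_{t'_j}),
\]
and we obtain $|E|+\Delta$ arc-disjoint paths in $D'$. Of the $|E|$ paths ending at the
$t_i$, at most $\Delta$ start at some $s'_j$. Break the corresponding slots and treat the
others as in (a). In both parts the result is a forest, since children keep the weight of
their slot.

For (c), use $\deg^+_{D[E]}=\deg^+_D-\beta(E)$. Permuting children does not change
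$\beta(E)$. Adding or removing one slot and one child changes it by at most $2$ in the
$\ell_1$-norm, and there are no more removals than additions.
\end{proof}

\section{Proof of Lemma~\ref{lem:exchange}}\label{app:exchange}
\begin{proof}
For $C\subseteq E\cup E^*$ let $\psi(C)=g(r(C))-w(C\cap E)$. This function is submodular. It
is non-negative by the monotonicity of $g$ and the assumption on $E$, and hence it is
subadditive. Let $J$ be the set of blocked slots. For $e\in J$ choose
$C_e\subseteq E\cup\{e\}$ with $w(C_e)>g(r(C_e))$. Then $e\in C_e$ and $\psi(C_e)<w(e)$. The
union $C$ of these sets contains $J$, so
\[
 2w(J)-w(E)\le g(r(J))-w(E)\le\psi(C)\le\sum_{e\in J}\psi(C_e)\le w(J).
\]
It follows that $w(J)\le w(E)$.
\end{proof}

\end{document}
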